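\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tors}{Tors}
\renewcommand{\theenumi}{\roman{enumi}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}
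\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Torsion exponents of string bordism and its higher analogues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 55N22; Secondary 57R90, 57R20, 55N34}

\begin{abstract}
We show that the torsion subgroup of the string bordism ring has exponent $24$. In contrast, the bordism ring of every higher connective cover of $BO$ contains $p$-torsion of arbitrarily large order at every prime $p$. The same happens for the covers of $BU$ beyond $BU\br6$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $M$ be a closed manifold whose stable normal bundle is lifted to the $(k-1)$-connected cover $BO\br k$ of $BO$, and assume that its Pontryagin numbers vanish. Then there is a positive integer $e$ with
\begin{equation}\label{question}
e\,[M]=0\in \pi_*MO\br k.
\end{equation}
One may ask whether a single $e$ serves for all such manifolds in all dimensions. For oriented manifolds, a theorem of Wall \cite{Wal60} says that $e=2$ does. For spin manifolds the same number works, as a consequence of the splitting of Anderson, Brown and Peterson \cite{ABP67}.

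This paper answers the question for every $k$ and at every prime. The first case after spin bordism is string bordism, $MString=MO\br8$. Giambalvo \cite{Gia71} proved that it has no $p$-torsion for $p\geq5$, and Hovey and Ravenel \cite{HR95} proved that its $3$-torsion is killed by $3$. The general method of \cite{HR95} for bounding torsion requires evenly graded homology. It therefore does not reach $MString$ at the prime $2$, nor the higher covers. The $2$-primary groups have been studied in a range by Gorbounov and Mahowald \cite{GM95}, and the nilpotent elements by Mathew, Naumann and Noel \cite{MNN15}. To our knowledge, no bound on the $2$-torsion in all dimensions has appeared in the literature, and the question has been open for $k\geq9$.

Our first result, Theorem \ref{main1}, is the equality
\begin{equation}\label{formula24}
24\cdot\Tors(\pi_*MString)=0.
\end{equation}
The number $24$ cannot be lowered because $\pi_3MString=\Z/24$. Our second result, Theorem \ref{main2}, says that string bordism is the last theory of the series with such a bound. For each prime $p$ we have
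\begin{eqnarray}
\pi_*MO\br k \mbox{ has $p$-torsion of bounded order}&\Longleftrightarrow& k\leq8,\label{formulaO}\\
\pi_*MU\br{2k} \mbox{ has $p$-torsion of bounded order}&\Longleftrightarrow& 2k\leq6.\label{formulaU}
\end{eqnarray}

The approach has parallels in the work of Laures and Olbermann \cite{LO18} on the action of the Morava stabilizer group on the string Thom class. They move the problem from the Thom spectrum to the classifying space, where the cannibalistic classes record how the operations change. They then isolate the new part of the answer by restricting to the fiber $K(\Z,3)$. On this fiber, a certain class $r_U-1$ on $BU\br6$ becomes a power series generator of Morava $E$-cohomology of height $2$.

Our proofs also involve cannibalistic classes, and we adapt the second step to the higher covers. The cannibalistic classes of the Milnor operations $Q_0,Q_1,Q_2$ vanish for string bundles. This reduces (\ref{formula24}) to the action of these operations on $H_*BString$, which we identify, up to a filtration, with a Koszul complex on the projective plane. The cannibalistic classes of the high primitive operations do not vanish on any cover. This shows that $\pi_*MO\br k$ has bounded torsion if and only if $MU_*MO\br k$ has. For the higher covers we then construct an analogue of $r_U-1$ at a height $n\geq3$. It restricts nontrivially to a fiber $K(\Z,n+1)$, but, unlike $r_U-1$, it vanishes at all lower heights. Such a class forces unbounded torsion. The real covers at the prime $2$ need a separate argument, in which we restrict to the fiber again and use an Adams operation.

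The proof of (\ref{formula24}) does not produce a splitting of $MString$, and it does not compute the individual bordism groups. The proofs of unboundedness are indirect, and we do not determine the first dimension in which an element of a given order occurs.

\section{Connective covers and their cannibalistic classes}

In this section we compare the torsion in the bordism ring with the torsion in the complex bordism of the Thom spectrum. The idea of using Wilson spaces and finite even complexes for such questions is due to Hovey and Ravenel \cite{HR95}.

\begin{convention}
From now on, spectra are localized at a prime $p$ unless otherwise stated. Homology without coefficients is taken mod $p$, and $A$ is the Steenrod algebra. We write $\ul{F}_i$ for $\Omega^\infty\Sigma^iF$. A spectrum is an \emph{even complex} if it is bounded below and has cells in even dimensions only. A graded group has \emph{bounded torsion} if one power of $p$ kills its torsion in all degrees.
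\end{convention}

Let $P$ be the quotient of $A$ by the two-sided ideal generated by the Bockstein. It acts on the cohomology of even complexes. Its dual is
$$P_*=\F_p[\xi_1,\xi_2,\ldots],\qquad |\xi_j|=2p^j-2,\qquad \Delta\xi_j=\sum_i\xi_{j-i}^{p^i}\otimes\xi_i.$$
We denote the primitive element dual to $\xi_j$ by $P_j$. Fix $k\geq1$ and let $R_0$ be the Thom spectrum of the infinite loop map
$$\ul{MU}_{2k}\lra \ul{ku}_{2k}=BU\br{2k}\lra BU.$$
It is an even complex of finite type by Wilson's theorem \cite{Wil73}. There are maps of $E_\infty$-rings $R_0\to MU\br{2k}\to MO\br k$.

For an operation $D$ and a bundle $V$ with Thom class $U$, the cannibalistic class is defined by $DU=\theta^D(V)\,U$.

\begin{lemma}\label{cannibal}
Let $j\geq k$.
\begin{enumerate}
\item For $p=2$, the class $\theta^{Q_j}\in H^*BO\br k$ is nonzero.
\item For all $p$, the class $\theta^{P_j}\in H^*\ul{MU}_{2k}$ is nonzero.
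\end{enumerate}
\end{lemma}
\begin{proof}
We use real line bundles in (i) and complex line bundles in (ii). The operation $D$ is a derivation which sends the Euler class $t$ of a line bundle $L$ to $t^{N+1}$. Here, $N=2^{j+1}-1$ in (i) and $N=p^j-1$ in (ii). Hence $\theta^D$ is additive and $\theta^D(L)=t^N$.

Consider $V=\prod_{i=1}^k(L_i-1)$ over a product of $k$ projective spaces. In (i) it lifts to $BO\br k$ because it comes from the smash product. In (ii) a lift to $\ul{MU}_{2k}$ is given by a product of Euler classes. By inclusion and exclusion, $\theta^D(V)$ is the sum of those terms of $(t_1+\cdots+t_k)^N$ which involve every variable. The number $N$ has at least $k$ nonzero digits in base $p$. Distributing them among the variables gives a term whose multinomial coefficient is nonzero mod $p$.
\end{proof}

\begin{lemma}\label{Smith}
There is a nonzero finite even complex $Z$ such that $\pi_*(R_0\wedge Z)$ is concentrated in even degrees.
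\end{lemma}
\begin{proof}
The Thom class induces a map of comodule algebras $H_*R_0\to P_*$. Let $J$ be its kernel and $B$ its image. Then $\bar P_*=P_*/B^+P_*$ is a quotient Hopf algebra. By \cite{AM74} it has the form
$$\bar P_*=P_*/(\xi_1^{p^{h(1)}},\xi_2^{p^{h(2)}},\ldots),\qquad 0\leq h(j)\leq\infty.$$
For $j\geq k$, Lemma \ref{cannibal} shows that $B$ contains $\xi_j$ modulo decomposables, so $h(j)=0$. Suppose that some $h(i)$ is infinite and take the largest such $i$. Then $h=h(2i)$ is finite, but the coproduct of $\xi_{2i}^{p^h}=0$ contains the nonzero term $\xi_i^{p^{i+h}}\otimes\xi_i^{p^h}$. This is impossible. Hence the dual $\bar P$ of $\bar P_*$ is a finite sub-Hopf algebra of $P$.

For each finite sub-Hopf algebra of $P$, the construction of J.~H.~Smith gives a nonzero finite even complex whose cohomology is free over it (see \cite[Appendix C]{Rav92} and \cite[Section 3]{Car24}). Let $Z$ be such a complex for $\bar P$.

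A commutative Hopf algebra is flat over each coideal subalgebra \cite{MW94}. In our connected graded situation, $P_*$ is therefore free over $B$. Under this condition, Takeuchi's theorem \cite[Theorem 1]{Tak79} says that every $P_*$-comodule with a compatible $B$-module structure is coinduced from $\bar P_*$. Thus $J^i/J^{i+1}\cong P_*\Box_{\bar P_*}V_i$ for some $V_i$, and
$$J^i/J^{i+1}\otimes H_*Z\cong P_*\Box_{\bar P_*}(V_i\otimes H_*Z)$$
is cofree. The $J$-adic filtration is finite in each degree, so $H^*(R_0\wedge Z)$ is a free $P$-module. The Adams $E_2$-term of $R_0\wedge Z$ is then a sum of even shifts of the one for $BP$. It is concentrated in even stems.
\end{proof}

\begin{prop}\label{compare}
Let $R$ be $MO\br k$ or $MU\br{2k}$. Then $\pi_*R$ has bounded torsion if and only if $MU_*R$ has bounded torsion.
\end{prop}
\begin{proof}
Take $Z$ as in Lemma \ref{Smith} and let $DZ$ be its dual. The groups $\pi_*(R_0\wedge Z\wedge DZ)$ vanish in odd degrees. In other words, the $R_0$-module $R_0\wedge Z$ has no essential self maps of odd degree. By induction over the cells of $MU$, the $R_0$-module $R_0\wedge Z\wedge MU$ is a wedge of even suspensions of $R_0\wedge Z$.

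After base change, $R\wedge Z\wedge MU$ is a wedge of suspensions of $R\wedge Z$. Since $Z$ is even, it is also a wedge of suspensions of $R\wedge MU$. Hence $MU_*R$ has bounded torsion if and only if $\pi_*(R\wedge Z)$ has.

Finally, $Z$ is rationally a nonempty finite wedge of spheres. So there are maps between $Z$ and this wedge whose two composites are multiplication by a power of $p$. It follows that $\pi_*(R\wedge Z)$ has bounded torsion if and only if $\pi_*R$ has.
\end{proof}

\section{The action of the Milnor operations}

In this section $p=2$. We determine enough of the action of the exterior algebra $\cE=E(Q_0,Q_1,Q_2)$ on $H_*BString$ to control its $\Ext$ groups.

The operation $Q_n$ acts on homology by transposition and lowers degrees by $d_n=2^{n+1}-1$. Let $S^s$ be the space of forms of degree $s$ in $\F_2[v_0,v_1,v_2]$ and give $v_n$ the stem $d_n-1$. For a homologically graded $\cE$-module $N$, let $\cH^s(N)$ be the cohomology of the complex
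$$N\otimes S^0\lra N\otimes S^1\lra N\otimes S^2\lra\cdots,\qquad d=\sum_{n=0}^2Q_n\otimes v_n.$$
The differential lowers the stem by one. If $X$ has finite type, then $\cH^s(H_*X)=\Ext^s_\cE(H^*X,\F_2)$.

\begin{definition}
We call $N$ \emph{good} if, for all $s\geq1$, the group $\cH^s(N)$ is concentrated in even stems and $v_0:\cH^s(N)\to\cH^{s+1}(N)$ is injective.
\end{definition}

\begin{thm}\label{good}
The module $H_*BString$ is good.
\end{thm}

The rest of the section is devoted to the proof.

\subsection{The action on the homology of $BO$}
Write $H_*BO=\F_2[b_1,b_2,\ldots]$ with the generators coming from $\R P^\infty$, and put $b(x)=1+\sum b_ix^i$. The $Q_n$ are derivations with
$$Q_nb(x)=x^{d_n}\,xb'(x).$$
We use the Witt generators of Husemoller \cite{Hus71} (see also \cite{Bak85}). Let $AH(t)$ be the mod $2$ reduction of the Artin--Hasse exponential, so that $t\,AH'(t)/AH(t)=\sum_{i\geq0}t^{2^i}$. The equation
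$$b(x)=\prod_{N\geq1}AH(a_Nx^N)$$
defines polynomial generators $a_N$ of $H_*BO$. For each odd $m$, the sequence $a_m,a_{2m},a_{4m},\ldots$ has the coproduct of Witt vector addition. For odd $m$ set
$$s_{m2^i}=a_m^{2^i},$$
and set $s_N=0$ for $N\leq0$. Logarithmic differentiation gives $xb'(x)/b(x)=\sum s_Nx^N$ and
$$\frac{Q_nb(x)}{b(x)}=\sum_{N\geq1}\sum_{i\geq0}a_N^{2^i-1}Q_n(a_N)\,x^{N2^i}.$$
Comparing the coefficients of $x^{m2^j}$ for odd $m$, we obtain
\begin{equation}\label{recursion}
Q_na_{m2^j}=s_{m2^j-d_n}+\sum_{i<j}a_{m2^i}^{2^{j-i}-1}\,Q_na_{m2^i}.
\end{equation}

\subsection{The action on the homology of $BString$}
Let $\alpha(N)$ be the number of ones in the binary expansion of $N$, and put $\epsilon(N)=\max(0,4-\alpha(N))$. By Stong \cite{Sto63}, the map $H^*BO\to H^*BString$ is onto, and its target is polynomial with one generator in each degree $i$ with $\alpha(i-1)\geq3$. The dual description below is known (compare \cite{Koc83,Bak85}). We include a proof for our choice of generators.

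\begin{lemma}\label{HBString}
The subalgebra $H=H_*BString$ of $H_*BO$ is $\F_2[a_N^{2^{\epsilon(N)}}\,|\,N\geq1]$.
\end{lemma}
\begin{proof}
Call the right hand side $H'$. It is a sub-Hopf algebra because $\epsilon(m2^j)=\epsilon(m)$. For odd $m$ we have $\alpha(m2^l-1)=\alpha(m)-1+l$, and this is at least $3$ exactly when $l\geq\epsilon(m)$. So $H'$ has one generator in each degree $i$ with $\alpha(i-1)\geq3$. In particular, it has the same Poincar\'e series as $H$.

Let $K$ be the Hopf algebra quotient of $H_*BO$ by $H$. Its dual lies in $H^*BO$ and is thus polynomial by Borel's theorem. The Poincar\'e series shows that the generators of the dual, and hence the primitives of $K$, lie in degrees $i$ with $\alpha(i-1)\leq2$. Suppose $H'\to K$ is nonzero in some positive degree. In the lowest such degree it kills decomposables and has primitive image, which the degrees do not allow. Hence $H'$ lies in the Hopf kernel $H$, and $H'=H$.
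\end{proof}

Let $L_0$ and $L_1$ be the spans of the $s_N$ with $\alpha(N-1)\geq3$ and $N$ even, respectively odd. Thus $L_1$ has the basis $s_m=a_m$ with $m$ odd and $\alpha(m)\geq4$. Such an $m$ is at least $15$. The inequality
\begin{equation}\label{digits}
\alpha(N-2^i)\geq\alpha(N)-1
\end{equation}
shows that there are well defined maps
$$\phi_n:L_1\lra L_0,\qquad \phi_n(s_m)=s_{m-d_n},\qquad n=0,1,2.$$
Write $\Gamma$ and $\Lambda$ for divided power and exterior algebras. We make $\Gamma(L_1)\otimes\Lambda(L_0)$ into an $\cE$-module by letting $Q_n$ be the derivation which vanishes on $L_0$ and satisfies
$$Q_n\gamma_i(s_m)=\gamma_{i-1}(s_m)\,\phi_n(s_m).$$

\begin{lemma}\label{filtration}
There is an exhaustive filtration $F_0\subset F_1\subset\cdots$ of $H$ by $\cE$-submodules with
$$\mathrm{gr}\,H\cong C\otimes\Gamma(L_1)\otimes\Lambda(L_0),$$
where $C$ is a trivial $\cE$-module in even degrees.
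\end{lemma}
\begin{proof}
Let $C$ be the polynomial algebra on the elements $a_N^{2^{\max(1,\epsilon(N))}}$ with $N$ even. We call the following elements \emph{letters}:
\begin{itemize}
\item the $a_{m2^j}$ with $m$ odd, $\alpha(m)\geq4$ and $j\geq0$, which get the weight $2^j$;
\item the $s_N\in L_0$, which get the weight $1$.
\end{itemize}
By Lemma \ref{HBString} and binary expansion of exponents, each monomial of $H$ is uniquely the product of a monomial of $C$ with distinct letters. Its weight is the sum of the weights of these letters. Let $F_w$ be the span of the monomials of weight at most $w$.

The square of a letter has less than twice its weight. Indeed, $a_m^2=s_{2m}$ and $s_N^2=s_{2N}$, while $a_{m2^j}^2\in C$ for $j\geq1$. Hence the filtration is multiplicative, and $\mathrm{gr}\,H$ is the exterior algebra over $C$ on the letters. Sending $a_{m2^j}$ to $\gamma_{2^j}(s_m)$ identifies it with $C\otimes\Gamma(L_1)\otimes\Lambda(L_0)$ as an algebra.

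The elements of $C$ and $L_0$ are squares in $H_*BO$, so $Q_n$ kills them. Since $\gamma_{2^j-1}=\gamma_1\gamma_2\gamma_4\cdots\gamma_{2^{j-1}}$, it remains to show
\begin{equation}\label{leading}
Q_na_{m2^j}\equiv a_ma_{2m}a_{4m}\cdots a_{m2^{j-1}}\,s_{m-d_n}\quad\mbox{mod }F_{2^j-1}.
\end{equation}
For $j=0$ this is (\ref{recursion}). For $j\geq1$ we use induction. The summand $i=j-1$ of (\ref{recursion}) gives the right hand side of (\ref{leading}). The other terms have weight less than $2^j$:
\begin{itemize}
\item The index $m2^j-d_n=(m2^j+1)-2^{n+1}$ is odd and has at least four binary ones by (\ref{digits}). So $s_{m2^j-d_n}$ is a letter of weight $1$.
\item For $1\leq i\leq j-2$, an odd power of $a_{m2^i}$ has weight $2^i$. So the $i$th summand lies in $F_{2^{i+1}}$.
\item For $i=0$ and $j\geq2$, the power $a_m^{2^j-1}=a_ms_{2m}\cdots s_{m2^{j-1}}$ has weight $j$. So the summand lies in $F_{j+1}$.\qedhere
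\end{itemize}
\end{proof}

\subsection{The Koszul complex}
We now pass from $\cE$-modules to complexes of sheaves on the projective plane $\PP^2$ over $\F_2$ with coordinates $v_0,v_1,v_2$. This device goes back to Bernstein, Gelfand and Gelfand \cite{BGG78}.

\begin{lemma}\label{closure}
Good modules are closed under even suspensions, direct sums, filtered colimits and extensions.
\end{lemma}
\begin{proof}
Only the last claim needs an argument. Let $N'\to N\to N''$ be an extension of good modules. The connecting map $\partial:\cH^s(N'')\to\cH^{s+1}(N')$ changes the parity of the stem, so it vanishes for $s\geq1$. For $s=0$ we get $v_0\partial(x)=\partial(v_0x)=0$ and hence $\partial(x)=0$. Thus $\cH^s(N)$ is an extension of $\cH^s(N'')$ by $\cH^s(N')$, compatibly with $v_0$.
\end{proof}

\begin{lemma}\label{Koszul}
The module $\Gamma(L_1)\otimes\Lambda(L_0)$ is good.
\end{lemma}
\begin{proof}
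By Lemma \ref{closure} we may replace $L_0$ and $L_1$ by their parts below a fixed degree. We may also restrict to the summand
$$K=\bigoplus_{i=0}^wK_i,\qquad K_i=\Gamma^i(L_1)\otimes\Lambda^{w-i}(L_0)$$
for a fixed $w$. Note that $K_0$ lies in even degrees.

For each nonzero point $(v_0,v_1,v_2)$ over an extension field, the map
$$\sum v_n\phi_n:\ s_m\mapsto v_0s_{m-1}+v_1s_{m-3}+v_2s_{m-7}$$
is injective. In fact, if we identify $s_N$ with $t^N$, it is multiplication by a nonzero Laurent polynomial. We therefore have an exact sequence of vector bundles
$$0\lra L_1\otimes\cO(-1)\lra L_0\otimes\cO\lra\mathcal V\lra0$$
on $\PP^2$. Fix an integer $t$ and set $\cK_i=K_i\otimes\cO(t-i)$. The Koszul complex
$$\cdots\lra\cK_2\lra\cK_1\lra\cK_0\lra(\Lambda^w\mathcal V)(t)\lra0$$
is exact. To see this, split the sequence of bundles locally and use that $\Gamma(x)\otimes\Lambda(dx)$ is acyclic. The global sections of $\cK_i$ are $K_i\otimes S^{t-i}$. Summing over $t$, we recover the complex which defines $\cH^*(K)$.

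Let $\cB_i$ be the image of $\cK_{i+1}\to\cK_i$, and suppose $s=t-i\geq1$. Since line bundles on $\PP^2$ have no $H^1$, the group $H^1(\cB_{i+1})$ injects into $H^2(\cB_{i+2})$. The latter is a quotient of
$$H^2(\cK_{i+3})=K_{i+3}\otimes H^2(\cO(s-3))=0.$$
Hence $H^0(\cK_{i+1})\to H^0(\cB_i)$ is onto. For $i\geq1$ this says that there is no cohomology at $K_i\otimes S^s$. For $i=0$ it gives
$$\cH^s(K)=H^0(\cK_0)/H^0(\cB_0)\subset H^0((\Lambda^w\mathcal V)(s)).$$
This group lies in even stems, and multiplication by $v_0$ is injective on the sections of a vector bundle.
\end{proof}

Theorem \ref{good} follows from Lemmas \ref{filtration}, \ref{closure} and \ref{Koszul}.

\section{The torsion of string bordism}

In this section we deduce the first main result from Theorem \ref{good}. It is stated integrally.

\begin{thm}\label{main1}
The torsion subgroup of the string bordism ring has exponent exactly $24$.
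\end{thm}

For the proof we localize at $2$ and abbreviate $MString$ by $M$. Let $A(2)\subset A$ be generated by $Sq^1,Sq^2,Sq^4$. We need two known results. First, Pengelley \cite{Pen83} showed that
$$H^*M\cong A\otimes_{A(2)}N$$
for some $A(2)$-module $N$. Below degree $16$, both $H^*BString$ and $A\otimes_{A(2)}\F_2$ have the Poincar\'e series of a polynomial ring on generators of degrees $8,12,14,15$. Hence
\begin{equation}\label{gap}
N^i=0\qquad\mbox{for }0<i<16.
\end{equation}
Second, there is the Hopkins--Mahowald complex $Y$, usually called $DA(1)$ (see \cite{Mat16}). It has eight cells, of dimensions $0,2,4,6,6,8,10,12$, and its cohomology is $A(2)\otimes_\cE\F_2$ as an $A(2)$-module. For every finite even complex $Z$, the usual shearing isomorphisms give
\begin{equation}\label{induced}
H^*(M\wedge Y\wedge Z)\cong A\otimes_\cE(N\otimes H^*Z).
\end{equation}

\begin{prop}\label{detect}
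Let $Z$ be a finite even complex. A torsion element of $\pi_*(M\wedge Y\wedge Z)$ vanishes if its image in mod $2$ homology does.
\end{prop}
\begin{proof}
Put $G=H^*(M\wedge Y\wedge Z)$. By (\ref{induced}) the action map $A\otimes_\cE G\to G$ has an $A$-linear section. Hence the restriction
$$\Ext_A(G,\F_2)\lra\Ext_\cE(G,\F_2)$$
is injective. It carries multiplication by $h_0$ to multiplication by $v_0$.

The cannibalistic classes of $Q_0,Q_1,Q_2$ vanish on the $7$-connected space $BString$, so the Thom isomorphism is $\cE$-linear. Also, $\cE$ acts trivially on $H^*(Y\wedge Z)$. As an $\cE$-module, $G$ is thus a sum of even suspensions of $H^*BString$. By Theorem \ref{good}, the Adams $E_2$-term in positive filtration lies in even stems, and $h_0$ acts injectively on it.

A differential has its target in positive filtration, so it can only be nonzero on a class $x$ of odd stem. For such a class $h_0x=0$. If $E_r=E_2$, then $h_0d_r(x)=0$ implies $d_r(x)=0$. Hence the spectral sequence collapses. It converges because the spectrum is bounded below and of finite type. A nonzero homotopy class with trivial Hurewicz image is therefore detected in positive filtration. All $h_0$-multiples of the detecting class are nonzero, so the homotopy class has infinite order.
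\end{proof}

Let $c:Y\to S^{12}$ be the projection onto the top cell.

\begin{lemma}\label{delta}
There is a class $\delta\in\pi_{12}(M\wedge Y)$ which vanishes in mod $2$ homology and satisfies
$$(1\wedge c)_*\delta=8\in\pi_0M.$$
\end{lemma}
\begin{proof}
The composite of coevaluation and evaluation
$$S^0\lra Y\wedge DY\lra S^0$$
is the Euler characteristic of $Y$, which is $8$. Let $u\in\pi_0(M\wedge Y\wedge DY)$ be the image of the coevaluation. The dual of $c$ is the inclusion $S^0\to\Sigma^{12}DY$ of the bottom cell. We extend $u$ along this inclusion, one cell at a time.

Each obstruction lies in an odd homotopy group of $M\wedge Y\wedge DY$. This group is torsion because the rational homology is even. Moreover, the obstruction factors through an even complex, so it vanishes in homology. By Proposition \ref{detect} it is zero.

Composing the extension with the evaluation gives a map $\Sigma^{12}DY\to M$ of degree $8$ on the bottom cell. Let $\delta$ be its adjoint. In cohomology, $\delta$ induces an $A$-linear map $A\otimes_\cE N\to\Sigma^{12}\F_2$. This map is zero by (\ref{gap}).
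\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $x\in\pi_*M$ be a torsion class. Then $x\delta\in\pi_*(M\wedge Y)$ is a torsion class which vanishes in mod $2$ homology. Proposition \ref{detect} gives $x\delta=0$, and hence
$$8x=(1\wedge c)_*(x\delta)=0.$$
The $3$-torsion is killed by $3$ \cite{HR95}, and there is no torsion at larger primes \cite{Gia71}. So the exponent divides $24$. Equality holds because $\pi_3MString=\pi_3S^0=\Z/24$.
\end{proof}

\begin{cor}
If all Pontryagin numbers of a closed string manifold vanish, then $24$ copies of it bound a string manifold. This applies to every closed string manifold whose dimension is not divisible by $4$.
\end{cor}
\begin{proof}
The Pontryagin numbers detect $\pi_*MString\otimes\Q$.
\end{proof}

\section{The torsion of the higher covers}

In this section we prove the second main result.

\begin{thm}\label{main2}
Let $p$ be any prime.
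\begin{enumerate}
\item The $p$-torsion of $\pi_*MO\br k$ is bounded if and only if $k\leq8$.
\item The $p$-torsion of $\pi_*MU\br{2k}$ is bounded if and only if $2k\leq6$.
\end{enumerate}
\end{thm}

By Proposition \ref{compare}, this is a question about the complex bordism of the Thom spectra. We first treat the cases in which $MU$ has a Thom isomorphism.

\subsection{The restriction to $K(\Z,n+1)$}
Fix $q\geq2$ and put
$$n=q+1,\qquad g=2(1+p+\cdots+p^q).$$
Let $\partial_i:BP\br{i-1}\to\Sigma^{2p^i-1}BP\br i$ be the boundary map in the cofiber sequence of $v_i$. Consider the spaces
$$X=\ul{BP\br1}_{2p+q+1},\qquad W=\ul{BP\br q}_{g},\qquad W'=\ul{BP\br q}_{g-2p^q+2}$$
and the maps
$$K(\Z_{(p)},n+1)\stackrel{j}{\lra}X\stackrel{f}{\lra}W\stackrel{v}{\lra}W'.$$
Here, $j$ is induced by $\partial_1$, the map $f$ by $\partial_q\cdots\partial_2$, and $v$ by $v_q$. Since $q\geq2$, the composite $vf$ is null. Stably, $W$ and $W'$ are even complexes \cite{Wil73,Wil75}. The classes defined by $fj$ were studied by Tamanoi \cite{Tam97} and by Ravenel, Wilson and Yagita.

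\begin{thm}[{\cite[Proposition 1.16]{RWY98}}]\label{RWY}
For every $t\geq1$ the sequence of Hopf algebras
$$K(t)_*\lra K(t)_*K(\Z_{(p)},q+2)\stackrel{(fj)_*}{\lra}K(t)_*W\stackrel{v_*}{\lra}K(t)_*W'$$
is exact.
\end{thm}

Let $E$ be Morava $E$-theory of height $n$. The space $K(\Z_{(p)},n+1)$ is $K(t)$-acyclic for $1\leq t<n$, and
\begin{equation}\label{powerseries}
E^0K(\Z_{(p)},n+1)\cong E^0K(\Z/p^\infty,n)\cong E^0[\![y]\!]
\end{equation}
(see \cite{RW80} and \cite[Section 2]{HL13}). By Theorem \ref{RWY}, the map $fj$ is onto in $K(n)$-cohomology. As $W$ is even, its classes with coefficients in the residue field of $E$ lift to $E$. So we can choose $w\in\tilde E^0W$ with $(fj)^*w\neq0$. We set
$$z=f^*w\in\tilde E^0X.$$

\begin{remark}
In the excluded case $q=1$ and $p=2$ we have $X=W=BU\br6$, and the class $r_U-1$ of \cite{LO18} is a possible choice of $z$. The next lemma fails in that case.
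\end{remark}

\begin{lemma}\label{lowerheight}
The image of $z$ in $(L_{K(t)}E)^0X$ vanishes for $0\leq t<n$.
\end{lemma}
\begin{proof}
For $t=0$ this holds because $\partial_q$ is rationally null. Let $t\geq1$ and $F=L_{K(t)}E$. Since $vf$ is null, it suffices to show that $v^*:F^*W'\to F^*W$ is onto. This map is dual to the map of free $F_*$-modules
$$v_*:F_*\otimes_{MU_*}MU_*W\lra F_*\otimes_{MU_*}MU_*W'.$$

The ring $F_*$ is complete with respect to $I=(p,v_1,\ldots,v_{t-1})$, and the formal group over $F_*/I$ has height exactly $t$. By Lazard's theorem, this formal group becomes isomorphic to that of $K(t)$ over a faithfully flat extension of $F_*/I$. Over this extension, $v_*$ is a base change of $K(t)_*W\to K(t)_*W'$. The latter map is injective by Theorem \ref{RWY}, and hence split.

Injectivity and projectivity descend along faithfully flat maps \cite{RG71}. So $v_*$ modulo $I$ is injective with projective cokernel, that is, split injective. Since the target of $v_*$ is free, every homomorphism from its source to $I^a$ extends over the target up to an error with values in $I^{a+1}$. The extension can be taken with values in $I^a$. Iterating and using completeness, we see that $v^*$ is onto.
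\end{proof}

\begin{lemma}\label{nilpotent}
The image of $z$ in $(L_{n-1}E)^0X$ is nilpotent.
\end{lemma}
\begin{proof}
We show by induction on $t<n$ that the ring spectrum $(L_tE)^{X_+}$ becomes trivial when $z$ is inverted. For $t=0$ this is Lemma \ref{lowerheight}. For $t\geq1$, the chromatic fracture square exhibits it as the pullback of
$$(L_{K(t)}E)^{X_+}\lra(L_{t-1}L_{K(t)}E)^{X_+}\longleftarrow(L_{t-1}E)^{X_+}.$$
By Lemma \ref{lowerheight} and the induction hypothesis, $z$ is nilpotent in each of these three rings. Inverting $z$ commutes with the pullback.
\end{proof}

\begin{prop}\label{BP1}
For $i\geq2p+3$ the torsion of $MU_*\ul{BP\br1}_i$ is unbounded.
\end{prop}
\begin{proof}
Take $q=i-2p-1$, so that the space is $X$. Suppose $p^e$ kills the torsion of $MU_*X$. This means that the comodule maps $p^e$ and $p^{e+1}$ have the same kernel. By Landweber exactness, the same is true for the uncompleted homology $E_*X=\pi_*(E\wedge X_+)$.

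Let $M_nE$ be the fiber of $E\to L_{n-1}E$. Its homotopy is a shift of
$$E_*/(p^\infty,u_1^\infty,\ldots,u_{n-1}^\infty),$$
which is an injective $E_*$-module. Hence, for every pointed space $T$, we have
\begin{equation}\label{UCT}
[\Sigma^\infty T,M_nE]\cong\Hom_{E_*}(\tilde E_*T,\pi_*M_nE).
\end{equation}
By Lemma \ref{nilpotent}, some power $z^N$ lifts to a map $\tilde z:\Sigma^\infty X\to M_nE$.

Now let $T=K(\Z/p^\infty,n)$ and map it to $X$ by the Bockstein followed by $j$. The module $\tilde E_*T$ is torsion, so its image in $E_*X$ is killed by $p^e$. By (\ref{UCT}), the restriction of $p^e\tilde z$ to $T$ is null. This gives
$$p^e\,(j^*z)^N=0\in E^0[\![y]\!].$$
But this ring is an integral domain of characteristic zero, and $j^*z\neq0$.
\end{proof}

\begin{cor}\label{oriented}
Let $R=MU\br{2k}$ with $2k\geq8$, or let $p$ be odd and $R=MO\br k$ with $k\geq9$. Then the torsion of $MU_*R$ is unbounded.
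\end{cor}
\begin{proof}
In both cases the universal bundle is $MU$-orientable at $p$, so we may replace $R$ by the classifying space. By the Adams splitting, $BU\br{2k}$ has the $p$-local factor $\ul{BP\br1}_{2k+2p-4}$. Likewise, $BO\br k$ has the factor $\ul{BP\br1}_{4l+2p-6}$ with $l=\lceil k/4\rceil\geq3$. Both indices are at least $2p+4$, and Proposition \ref{BP1} applies.
\end{proof}

\subsection{The action of the Adams operation}
It remains to consider $p=2$ and
$$X=BO\br k,\qquad R=MO\br k,\qquad k\geq9.$$
We may assume $k\equiv0,1,2,4$ mod $8$. Let $\psi:X\to X$ be induced by the Adams operation $\psi^3$ on $BO$. It acts on $H_{2d}(X;\Q)$ by $3^d$, and it fixes the fundamental class $\iota\in H^kX$. We will show that bounded torsion imposes a polynomial identity on $\psi$, and that this identity is violated by classes which are detected on an Eilenberg--MacLane fiber.

The K\"unneth spectral sequence \cite[Chapter IV]{EKMM97}
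\begin{equation}\label{Kunneth}
\Tor^{MU_*}_{s,t}(\Z/2^r,MU_*R)\Longrightarrow H_{s+t}(R;\Z/2^r)
\end{equation}
defines a filtration $F_0\subset F_1\subset\cdots$ of its target by the homological degree $s$.

\begin{lemma}\label{finitefiltration}
For all $r\geq1$ we have $2\,H_*(R;\Z/2^r)\subset F_{k+1}$.
\end{lemma}
\begin{proof}
Let $\cE'=E(Q_{k+1},Q_{k+2},\ldots)$. By Lemma \ref{cannibal}, the action on the Thom class gives a coalgebra map $\cE'\to H^*R$ which is injective on primitives, and hence injective. By the theorem of Milnor and Moore, $H^*R$ is free over $\cE'$. Put
$$R'=MU/(v_1,\ldots,v_k)\wedge R.$$
The cohomology of $MU/(2,v_1,\ldots,v_k)$ is a sum of suspensions of $A\otimes_{\cE'}\F_2$. Thus $H^*(R'/2)$ is a sum of suspensions of $A\otimes_{\cE'}H^*R$, which is free over $A$.

Let $\overline{H\Z}$ be the cofiber of the unit of $H\Z$. Its cohomology $L$ is free over $E(Q_0)$. Choose a complement $G^i$ of the image of $Q_0$ in each $L^i$. The $A$-submodules $G^i\oplus L^{>i}$ filter $L$, and the quotients are sums of suspensions of $H^*(S^0/2)$. Hence $H^*R'\otimes L$ is free over $A$. It follows that $\overline{H\Z}\wedge R'$ is a wedge of suspensions of $H\F_2$, and so is $\overline{H\Z}\wedge R'/2^r$. Therefore $2$ kills the cokernel of the first map in
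$$\pi_*(R'/2^r)\lra H_*(R';\Z/2^r)\lra H_*(R;\Z/2^r).$$
The second map is induced by $MU/(v_1,\ldots,v_k)\to H\Z$ and the product of $H\Z$. The unit $R\to R'$ provides a section of it.

The composite is induced by the $MU$-module map $MU/(2^r,v_1,\ldots,v_k)\to H\Z/2^r$. The homotopy of its source has projective dimension $k+1$ over $MU_*$. By naturality of (\ref{Kunneth}), the image of the composite lies in $F_{k+1}$.
\end{proof}

\begin{lemma}\label{identity}
Suppose $2^e$ kills the torsion of $MU_*R$. Then, for all $m$ and $r$, the operator
$$2^{1+e(k+2)}\prod_{s=0}^{k+1}\left(\psi^*-3^{\lfloor(m-s)/2\rfloor}\right)$$
vanishes on $H^m(X;\Z/2^r)$.
\end{lemma}
\begin{proof}
By the Adams conjecture \cite{Qui71}, the map $\psi$ preserves the $2$-local oriented spherical fibration over $X$. There is no $\lim^1$ problem, since the classifying space of these fibrations has finite homotopy groups. We obtain a map $\Psi:R\to R$ which induces $\psi_*$ under the Thom isomorphism.

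The change of coordinate $x\mapsto[3](x)/3$ defines a ring map $\psi_{MU}:MU\to MU$ which multiplies $\pi_{2d}$ by $3^d$. A homotopy ring map from $MU$ to an $E_2$-ring with even homotopy lifts to an $E_2$-map \cite{CM15}. So the pair of maps $\psi_{MU}$ and $\Phi=\psi_{MU}\wedge\Psi$ acts on the spectral sequence (\ref{Kunneth}). On the target it induces $\psi_*$.

Let $\lambda$ be the map which multiplies $MU_{2d}R$ by $3^d$. On the even part of $MU_*R$, both $\Phi$ and $\lambda$ are semilinear over $\psi_{MU}$, and they agree rationally. Hence $2^e(\Phi-\lambda)=0$. The map $\lambda$ induces multiplication by $3^{t/2}$ on $\Tor_{s,t}$ for even $t$. The odd part of $MU_*R$ is torsion, so $2^e$ kills $\Tor_{s,t}$ for odd $t$. In both cases the operator $2^e(\psi_*-3^{\lfloor(m-s)/2\rfloor})$ vanishes on $F_s/F_{s-1}$ in degree $m$. Lemma \ref{finitefiltration} now gives the identity in homology. The claim follows by applying $\Hom(-,\Z/2^r)$.
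\end{proof}

\begin{lemma}\label{invariant}
For every $j\geq1$ there is an integer $c>0$ with the following property. For all $r\geq1$, the group $H^{2^rc+j}(X;\Z/2^{r+1})$ contains a class of order $2^{r+1}$ which is fixed by $\psi^*$.
\end{lemma}
\begin{proof}
Let $K=K(\pi,l)\to X$ be the fiber of the map to the preceding stage of the Whitehead tower of $BO$. We have $l=k-a\geq7$, where $a=5,2,2,3$ for $k\equiv0,1,2,4$ mod $8$, respectively. The class $\iota$ restricts to $Sq^a\iota_l$ \cite{Sto63}.

We recall the Bockstein spectral sequence of $K$ from \cite[Theorem 10.4]{May70}. Let $\mathcal S$ be the set of those polynomial generators $Sq^I\iota_l$ of $H^*K$ which have even degree and for which $I$ is nonempty and begins with an even entry. For $r\geq1$, the page $E_{r+1}$ contains the algebra
$$\bigotimes_{x\in\mathcal S}\F_2[x^{2^r}]\otimes\Lambda(\beta_{r+1}x^{2^r}).$$
For $t\geq1$ consider the admissible sequences
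$$I=(2^ta,\ldots,2a,a)\mbox{ for even }k,\qquad I=(5\cdot2^t,\ldots,10,5,2)\mbox{ for odd }k.$$
They have excess at most $5$ and end in $a$. So they give infinitely many elements of $\mathcal S$ which are restrictions of Steenrod operations on $\iota$. Choose $j$ of them and let $x_1,\ldots,x_j\in H^*X$ be these lifts. Each $x_i$ is fixed by $\psi^*$.

The $r$-fold Pontryagin square of $x_i$ is a natural lift of $x_i^{2^r}$ to coefficients in $\Z/2^{r+1}$. Let $y_i\in H^*(X;\Z)$ be its Bockstein. Then $y_i$ is fixed by $\psi^*$ and represents $\beta_{r+1}x_i^{2^r}$. The product $y_1\cdots y_j$ has degree $2^rc+j$, where $c$ is the sum of the degrees of the $x_i$. Its restriction to $K$ is nonzero in $E_{r+1}$. Hence its reduction mod $2^{r+1}$ has order exactly $2^{r+1}$.
\end{proof}

\begin{prop}\label{realtwo}
For $p=2$ and $k\geq9$ the torsion of $MU_*MO\br k$ is unbounded.
\end{prop}
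\begin{proof}
Suppose that it is killed by $2^e$. Apply Lemma \ref{identity} to the classes of Lemma \ref{invariant} with $j=k+3$. For every $r\geq1$ we find that $2^{r+1}$ divides the integer
$$2^{1+e(k+2)}\prod_{s=0}^{k+1}\left(1-3^{\,2^{r-1}c+\lfloor(k+3-s)/2\rfloor}\right).$$
So these integers tend to zero $2$-adically. On the other hand, $3^{2^{r-1}c}$ tends to $1$, and each $\lfloor(k+3-s)/2\rfloor$ is positive. The limit is therefore nonzero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
For $k\leq8$, the spectrum $MO\br k$ is one of $MO$, $MSO$, $MSpin$ and $MString$. The first is killed by $2$. The others have bounded torsion by \cite{Wal60}, \cite{ABP67} and Theorem \ref{main1}. For $2k\leq6$, the spectrum $MU\br{2k}$ is an even complex. Its complex bordism is then torsion free, and Proposition \ref{compare} applies (compare \cite{HR95}). In all remaining cases the torsion is unbounded by Proposition \ref{compare} together with Corollary \ref{oriented} and Proposition \ref{realtwo}.
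\end{proof}

\end{document}
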